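\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\Br{{\rm Br}}\def\Pic{{\rm Pic}}\def\CH{{\rm CH}}\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}\def\Ker{{\rm Ker}}\def\Sel{{\rm Sel}}\def\Sha{{\rm Sha}}
\def\Nm{{\rm Nm}}\def\dv{{\rm div}}\def\nr{{\rm nr}}\def\H{{\rm H}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}\def\A{{\mathbb A}}
\def\P{{\mathbb P}}\def\O{{\cal O}}\def\ov{\overline}\def\lra{\longrightarrow}
\def\la{\langle}\def\ra{\rangle}\def\tC{\widetilde C}
\def\QZ{\Q_\ell/\Z_\ell}\def\mm{\mu_\ell^{\otimes2}}

\title{Unramified cohomology and zero-cycles\\ on diagonal and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\noindent
We consider surfaces over number fields with torsion-free geometric Picard group and a zero-cycle of degree one. Assuming that Tate--Shafarevich groups of abelian varieties are finite, we prove the Hasse principle for their third unramified cohomology. We deduce that the Brauer--Manin obstruction is the only one for zero-cycles on those which are diagonal surfaces over $\Q$, of any degree, or K3 surfaces of odd Picard rank.
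\end{abstract}

\tableofcontents

\section*{Introduction}

One computes the Brauer group of a variety over a number field $k$ in the hope that it explains all the constraints that global points impose on local ones. Gvirtz and Skorobogatov \cite{GS} made this computation possible for diagonal surfaces. Here we ask whether the hope is justified.

For zero-cycles there is a precise prediction, conjecture (E) of Colliot-Th\'el\`ene--Sansuc and Kato--Saito, see \cite[Conj.~15.1.3]{CTS}. It says that for every smooth, projective, geometrically integral $X$ the complex
$$\widehat\CH_0(X)\lra\prod_v\widehat\CH{}'_0(X_{k_v})\lra\Hom(\Br(X),\Q/\Z)$$
is exact. The hat denotes the inverse limit of the quotients modulo $n$, and $\CH_0'$ is $\CH_0$, taken modulo norms from $\mathbb C$ when $v$ is archimedean.

The conjecture is known for curves whose Jacobian has finite Tate--Shafarevich group \cite{Sa}, for conic bundles over $\P^1$ \cite{Sal}, and for many fibrations with rationally connected fibres \cite{HW}. Little is known for surfaces with $p_g>0$. Ieronymou \cite{Ie} derives a form of it for K3 surfaces from Skorobogatov's conjecture on rational points. Gazaki and Love \cite{GL} treat certain Kummer surfaces at certain primes. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS} find zero-cycles of degree one on general surfaces $y^2=f_1(x_1)f_2(x_2)$, assuming the finiteness of Tate--Shafarevich groups.

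Over global function fields the conjecture is tied to the integral Tate conjecture and to third unramified cohomology, see \cite{CK,TX}. Over number fields, Kato \cite{Ka} and Jannsen \cite{Ja} proved a Hasse principle for the cohomology of degree $\dim X+2$ of the function field of $X$. One degree lower it fails for curves, because of the Tate--Shafarevich group. We show that for a large class of surfaces it holds in this degree for unramified classes.

\medskip

\noindent{\bf Main theorem.} {\em Assume that the primary components of the Tate--Shafarevich groups of abelian varieties over number fields are finite. Let $X$ be a smooth, projective, geometrically integral surface over a number field $k$, such that $\Pic(\ov X)$ is torsion-free and $X$ has a zero-cycle of degree one.

\smallskip

\noindent{\rm (1)} The map $\H^3_\nr(X,\Q/\Z(2))\to\prod_v\H^3_\nr(X_{k_v},\Q/\Z(2))$ is injective.

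\smallskip

\noindent{\rm (2)} Conjecture {\rm (E)} holds for $X$ in each of the following cases:

{\rm (i)} $X$ is a diagonal surface $\sum_{i=0}^3a_ix_i^d=0$ and $k$ has a real place;

{\rm (ii)} $X$ is a K3 surface of odd geometric Picard rank;

{\rm (iii)} $p_g(X)=0$.}

\medskip

Case (ii) includes quartic surfaces of Picard rank one, and case (i) includes surfaces of general type. A more general criterion is given in Theorem \ref{E}. For the surfaces of \cite{GS} the proof gives the following statement.

\medskip

\noindent{\bf Corollary.} {\em Under the same finiteness assumption, let $X$ be a diagonal surface over $\Q$ with a zero-cycle of degree one. Let $(z_v)$ be local zero-cycles of the same degree, orthogonal to $\Br(X)$. For every $n\geq1$ there is a zero-cycle $z$ on $X$ such that $z-z_v\in n\,\CH_0(X_{\Q_v})$ for all $v$.}

\medskip

We do not prove that a zero-cycle of degree one exists when there is no Brauer--Manin obstruction to it. Its existence is used in an essential way.

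Let $\xi$ be a locally trivial unramified class of prime order $\ell$. The proof that $\xi=0$ has three steps.

\smallskip

(a) Construct a variety $W$ whose function field kills $\xi$, with no geometric \'etale $\Z/\ell$-cover and no $\ell$-primary Brauer--Manin obstruction.

(b) Find a curve $Y\to W$ with a class of degree one in $\H^2(Y,\mu_\ell)$ whose image $\alpha\in\Br(Y)$ is locally trivial. Then $\xi$ is the corestriction of an unramified class $\alpha\cup u$ on a surface fibred over $Y$.

(c) Deform $\alpha\cup u$ to zero along a curve. Show that the difference of the two end points is equivalent to a sum of closed points that split $\alpha$.

\smallskip

Step (c) relies on Swinnerton-Dyer's method of forcing rational points by making Selmer groups small \cite{SD}. We use it in a form close to that of Harpaz and Skorobogatov \cite{HS}, with the dihedral twists of Mazur and Rubin \cite{MR} for odd $\ell$. This is the only place where Tate--Shafarevich groups enter. Step (b) borrows from Harari's specialisation of Brauer groups \cite{Ha} and from Moret-Bailly's construction of integral points \cite{MB}. Part (2) uses primes at which the Picard rank jumps, a phenomenon studied for K3 surfaces by Charles \cite{Ch}.

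Section 1 contains geometric preliminaries. Step (a) is carried out in Section 2. Section 3 deals with Selmer groups of twists, and Section 4 with the curve $Y$. The main theorem is proved in Section 5.

\section{Curves and chains}

We fix a prime $\ell$. All ground fields have characteristic zero. A variety is {\em nice} if it is smooth, projective and geometrically integral. A nice variety $V$ is {\em $\ell$-connected} if $\H^1(\ov V,\Z/\ell)=0$. Homology is geometric, with coefficients in $\Z_\ell$ unless stated otherwise, and relative homology is that of the mapping cone. We write $M^*=\Hom(M,\QZ(1))$.

\subsection{Linear systems}

Let $Y$ be a general complete intersection curve of sufficiently ample divisors in a nice variety $V$ of dimension at least 2. We use the following facts from Lefschetz theory. The group $\H_2(V,Y)$ is generated by thimbles $\Delta$, which are conjugate up to sign under monodromy. The vanishing cycles $\delta=\partial\Delta$ generate $\Ker[\H_1(Y)\to\H_1(V)]$. The local monodromy is $x\mapsto x\pm\la\partial x,\delta\ra\Delta$, and for every $\delta$ there is a $\delta'$ with $\la\delta,\delta'\ra=1$. Moreover, the codimension of the locus of non-integral complete intersections tends to infinity with the degrees \cite{Ben}.

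Over a number field we choose members of a linear system by weak approximation. Hilbert irreducibility amounts to finitely many further local conditions \cite{Ek}. By the geometric sieve \cite[\S3]{BBL}, we can also avoid a given subset of codimension 2 modulo all remaining primes, once sufficiently many have been set aside.

Let $\A$ be an affine space and let $M$ be a Galois module over its function field. We write $\H^i(\A^{(1)},M)$ for the limit of the groups $\H^i(U,j_*M)$, where $j$ is the inclusion of the generic point and $\A\setminus U$ has codimension at least 2.

\begin{lem}\label{van}
Let $T$ be a smooth, geometrically integral variety, $\A$ a vector space, and ${\cal Z}\subset T\times\A$ a vector subbundle over $T$. Assume that the fibres $Z_a$, $a\in\A$, are geometrically integral curves outside a subset of codimension $>\dim T+2$. Assume that $\H_1(Z_a^{\rm sm})\to\H_1(T)$ is surjective for $a$ of codimension $\leq1$. Let $M$ be the geometric relative cohomology $\H^2(T,Z_\eta)$ of the generic fibre, with coefficients $\mu_\ell$ or $\QZ(1)$. Then $\H^1(\A^{(1)},M)=0$.

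If $T$ is an $\ell$-connected surface, the class of $Z_\eta$ is not divisible by $\ell$, and the coefficients are $\mu_\ell$, then also $\H^2(\A^{(1)},M)=0$.
\end{lem}
{\em Proof.} Let $\cal R$ be the direct image on $\A$ of the cohomology complex of the pair $(T\times\A,{\cal Z})$. By homotopy invariance, $\H^*(\A,{\cal R})=0$.

By purity, the local cohomology of $\cal R$ at a geometric point $a$ of codimension $c\in\{1,2\}$ vanishes in degrees $\leq2c$. In degree $2c+1$ it is a twist of $\Ker[\H^1(T)\to\H^1(Z_a^{\rm sm})]$. In higher codimension it vanishes in degrees $\leq5$. Hence for small $U$ as above we have ${\cal R}^0={\cal R}^1=0$, ${\cal R}^2=j_*M$ and $\H^3(U,{\cal R})=0$. In the second case we also have ${\cal R}^3=0$ and $\H^4(U,{\cal R})=0$. Now apply the Leray spectral sequence. $\Box$

\subsection{Chains on a surface}

Let $X$ be an $\ell$-connected surface over a field $E$, with $x_0\in X(E)$. Let ${\cal G}(X)$ be the union of the groups $\H^3(U,\mm)$ with $X\setminus U$ finite; the transition maps are injective by purity. An element $\theta\in{\cal G}(X)$ has a boundary $\partial\theta$, which is a zero-cycle modulo $\ell$ of degree zero. It also has a generic value $\theta_\eta\in\H^3_\nr(X,\mm)$, and every unramified class is such a value.

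A morphism $\iota\colon C\to X$ from a smooth projective curve and a function $u\in E(C)^\times$ give a Gysin class $[C,u]\in{\cal G}(X)$ with boundary $\iota_*\dv(u)$. Sums of these classes are called {\em chains}. By localisation, $\theta$ is a chain if and only if $\theta_\eta=0$. We shall often use that a class on a smooth variety which vanishes generically vanishes near any finite set of points \cite{BO}.

Suppose that $C$ is nice and that $\iota_*C$ is not divisible by $\ell$ in $\Pic(\ov X)$. The cone $\cal K$ of the Gysin map $R\Gamma(\ov C,\mu_\ell)[-2]\to R\Gamma(\ov X,\mm)$ has two non-zero cohomology groups: $\mm$ in degree 0 and
$$H=\H_2(X,C;\Z/\ell)$$
in degree 2. A divisor $D$ on $C$ and a class $\theta$ with $\partial\theta=\iota_*D$ define an element of $\H^3(E,{\cal K})$. It vanishes exactly when $\theta=[C,u]$ with $\dv(u)\equiv D\bmod\ell$. Its image in $\H^1(E,H)$ defines an $H$-torsor $\Omega=\Omega(C,D,\theta)$. This construction is additive in $(D,\theta)$ and works in families. If $\theta_\eta$ specialises to zero at $x_0$, then the term $\H^3(E,\mm)$ does not interfere, and
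\begin{equation}\label{om}
\Omega(E)\neq\emptyset\iff\theta=[C,u]\ \text{ for some $u$ with }\dv(u)\equiv D\bmod\ell.
\end{equation}

\begin{lem}\label{smooth}
Let $X'\to X$ be a sequence of blow-ups. Let $C_0\subset X'$ be a curve with simple normal crossings. Let $u$ be a family of functions on its components, whose two orders at each node are opposite and non-zero modulo $\ell$. Let $G\subset X'$ be a curve meeting $C_0$ in finitely many smooth points of $C_0$. Let $X''\to X'$ be a blow-up away from $C_0\cup G$, with an effective exceptional divisor $G'$. Let $L=C_0+G'+\ell M$ with $M$ sufficiently ample.

Then there are a smooth $C\in|L|$ and $u'\in E(C)^\times$ with $[C,u']=[C_0,u]$ in ${\cal G}(X)$. Moreover, modulo $\ell$ we have the equalities of zero-cycles $\dv(u')=\dv(u)$ and $C\cdot G_i=C_0\cdot G_i$, for each component $G_i$ of $G$.
\end{lem}
{\em Proof.} At a node $xy=0$ with orders $\pm a$, the family $u$ has the same orders and leading terms, modulo $\ell$-th powers, as $(c_1x+c_2y^{\ell-1})^a$ for suitable $c_1,c_2$. So, after multiplying by $\ell$-th powers, $u$ is the restriction of a function $u'$ on $X'$ whose divisor has smooth support at the nodes. We may take $u'$ to be a unit at the centres of $X''\to X'$.

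Let $R$ be the union of $G$ and the support of $\dv(u')$. Let $s_0$ and $s_R$ be equations of $C_0+G'$ and $R$. For general sections $r$ of $M$ and $h$ of $L-R$, put
$$s_t=s_0r^\ell+t\,s_Rh .$$
The curve $C=\{s_1=0\}$ is smooth off $R$ by Bertini's theorem. It is smooth at smooth points of $R$ because $h$ is general, and at singular points of $R$ because $C_0$ is smooth there. Since $s_t|_R$ does not depend on $t$, we get the equalities of zero-cycles. For the same reason, $(\{s_t=0\},u')$ defines a class on $U\times\A^1$ with $X\setminus U$ finite. Its values at $t=0$ and $t=1$ agree by homotopy invariance. $\Box$

\begin{cor}\label{pres}
Let $\theta$ be a chain, $Z\subset X$ a finite set containing the support of $\partial\theta$, and $L_0\in\Pic(X)$. There are a sequence of blow-ups $X'\to X$ away from $Z$ and a smooth curve $C\subset X'$ through $Z$, as ample as we please, such that $\iota_*C\equiv L_0$ and $\theta=[C,u]$ with $\dv(u)\equiv\partial\theta$ modulo $\ell$.
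\end{cor}
{\em Proof.} Take a smooth curve $C_1\supset Z$ and a function $u_1$ with divisor $\partial\theta$ near $Z$. Then $\theta-[C_1,u_1]$ extends over $Z$, so it is a chain supported away from $Z$. Add a component with the function 1 to adjust the class of the total support. Blow up to obtain simple normal crossings, and write the pull-back of $\theta$ as a chain on the total transform. The orders at each node are opposite modulo $\ell$. Blow up the nodes where they are zero, and discard these last exceptional curves. Now apply Lemma \ref{smooth}, with $G$ transversal to $C_1$ at $Z$. $\Box$

\begin{lem}\label{push}
Let $C$ range over the smooth members through $Z$ of a sufficiently ample linear system on $X'$, with $\iota_*C$ not divisible by $\ell$. Let $\theta\in{\cal G}(X)$ have non-zero boundary supported on $Z$. Then the total space of the torsors $\Omega(C,\partial\theta,\theta)$ is geometrically integral, and its geometric fundamental group fixes no non-zero element of $\H^1(\ov C,\Z/\ell)$.
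\end{lem}
{\em Proof.} Let $x$ have coefficient $a\neq0$ in $\partial\theta$. Near a member with a node at $x=(0,0)$ the system has the form $(t_1+b_1)(t_2+b_2)=b_1b_2$. The loop $(b_1,b_2)=(\varepsilon e^{i\varphi},\varepsilon e^{-i\varphi})$ moves $x$ once round the vanishing cycle. So it acts trivially on $H$ and translates $\Omega$ by $\pm a\Delta$. The conjugates of $\Delta$ generate $H$, hence the monodromy group contains all translations. It is therefore transitive, and the stabiliser of a point has the same image in ${\rm Aut}\,\H^1(\ov C,\Z/\ell)$ as the whole group. $\Box$

\section{A splitting variety}

The result of this section is unconditional.

\begin{theo}\label{W}
Let $X$ be an $\ell$-connected surface with a rational point over a number field $K$. Let $\xi\in\H^3_\nr(X,\mm)$ vanish over every $K_v$. After an extension of $K$ of degree prime to $\ell$, there is an $\ell$-connected variety $W$ with an adelic point orthogonal to $\Br(W)\{\ell\}$, such that $\xi$ vanishes in $\H^3(K(W\times X),\mm)$.
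\end{theo}

The value of $\xi$ at a rational point is zero, since $\H^3(K,\mm)$ is detected at the real places. So (\ref{om}) applies whenever $\theta_\eta=\xi$. Fix $L_0\in\Pic(X)=\Pic(\ov X)^{\Gal}$ not divisible by $\ell$ in $\Pic(\ov X)$.

\subsection{Dividing the generic point}

\begin{lem}\label{T}
After an extension of degree prime to $\ell$, there are a nice variety $T$ of dimension $\geq3$ and a morphism $f\colon T\to X$ with the following properties. The generic fibre of $f$ is geometrically integral, and the smooth locus of $f$ maps onto the complement of a finite set. There are a general point $t_0\in T(K)$, with $x_0=f(t_0)$, and a cycle $Z_T$ of codimension $2$ on $T$, such that
$$\Gamma_f-T\times x_0-Z_T\times X=0\quad\text{in }\ \CH^2(T\times X)/\ell .$$
\end{lem}
{\em Proof.} Let $x_1\in X(K)$. Consider triples $(x,C,D)$, where $C$ is a smooth curve through $x$ and $x_1$ in a sufficiently ample class congruent to $L_0$, and $D\in\Pic^0(C)$ satisfies $\ell D=x-x_1$. Let $T_1$ be a smooth compactification of the variety of triples, mapping to $X$ by $x$. It has a $K$-point, where $x=x_1$ and $D=0$. Its generic fibre is geometrically integral by Lemma \ref{push}, and it has smooth points over every $x\neq x_1$.

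Modulo $\ell$, the class of $\Gamma_f-T_1\times x_1$ is supported over a divisor of $T_1$. As $\H^1(X,\O)=0$, it is the sum of a cycle $Z_T\times X$ and of norms of products of divisors $R_i\times D_i$ defined over finite extensions $K_i/K$. Write each $R_i$ as a difference of very ample classes. For each of these classes, choose general sections $s_j$ without common zeros which agree at the $K$-point, and adjoin $\ell$-th roots of all $s_j/s_0$, using Weil restriction from $K_i$. Let $T\to T_1$ be a smooth projective model of this cover. Then $R_i$ is divisible by $\ell$ on $T_{K_i}$, and the other properties persist by Bertini's theorem.

Since $T(K)\neq\emptyset$, closed points of degree prime to $\ell$ are dense in $T$. Take a general one for $t_0$. Specialising at $t_0$ shows that $x_0-x_1$ is divisible by $\ell$. $\Box$

\medskip

A rational equivalence realising this relation gives a family of chains $\Theta_t$, for $t\in T\setminus|Z_T|$, with $\partial\Theta_t=f(t)-x_0$. Let $X^\circ\ni x_0$ be an open set over which $f$ is smooth with geometrically integral fibres, none contained in $|Z_T|$.

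\subsection{Local points}

Choose $\theta\in{\cal G}(X)$ with $\theta_\eta=\xi$. Adding a chain, we may assume that $\partial\theta=\sum a_xx$ is non-zero and supported in $X^\circ$. Let $Z$ be the union of its support and $x_0$.

\begin{lem}\label{loc}
There are a finite set $P$ with $Z\subset P\subset X^\circ$ and a class $L$ on the blow-up $X'$ of $X$ at $P$, with exceptional curves $E_x$, such that the following holds. The class $L$ is an arbitrarily high multiple of an ample class, its image on $X$ is $\equiv L_0$, and $L\cdot E_x\equiv1\bmod\ell$ for the geometric points $x$ of $Z$. For every $v$ there is a smooth $C\in|L|$ over $K_v$ such that $\Omega(C,\sum a_x\,C\cdot E_x,\theta)$ has a $K_v$-point.
\end{lem}
{\em Proof.} Apply Lemma \ref{push} to a class congruent to $L_0$ on $X$. We get a smooth, geometrically integral variety $\Omega_0$. Its $K_v$-points are Zariski dense for $v$ outside a finite set $S$.

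For $v\in S$, Corollary \ref{pres} gives a curve $C_v$ on an iterated blow-up of $X_{K_v}$, and a $K_v$-point of its torsor. The variety of triples (centres, curve, point of the torsor) is smooth over the irreducible variety of centres, because $C_v$ is sufficiently ample. So we can move the centres slightly. We may thus assume that they are distinct algebraic points of $X_{K_v}$, and that all centres, for all $v\in S$, lie over distinct closed points of $X^\circ\setminus Z$. Let $P$ consist of these closed points and $Z$. Moving $C_v$ slightly, we may assume that it avoids the points of $P_{K_v}$ other than $Z$ and its own centres.

Take $L\equiv L_0-\sum m_xE_x\bmod\ell$, where $m_x=1$ for $x\in Z$, and otherwise $m_x$ is the multiplicity of the relevant $C_v$ at the centre over $x$. Apply Lemma \ref{smooth}, with $G=\bigcup_{x\in Z}E_x$, to each $C_v$ and to the generic curve over $K(\Omega_0)$. In the last case we get a rational map from $\Omega_0$ to the new total space, which settles all $v\notin S$. $\Box$

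\subsection{Construction of $W$}

Let $T'$ be the blow-up of $T\times_XX'$ along the curve $E_{x_0}\times t_0$. Let $T^\circ\subset T'$ be the locus where $T'\to X'$ is smooth, with the exceptional divisor and the inverse image of $|Z_T|$ removed. Let $\O(1)$ be a high power of an ample sheaf on $T'$, of degree prime to $\ell$ on the exceptional fibres. Put
$$\A=\H^0(X',L)\oplus\H^0(T',\O(1))^{\dim T-2}.$$
The generic point of $\A$ defines a curve $C\subset X'$ and a complete intersection curve $\tC$ in its inverse image $T'_C$. The exceptional divisor cuts out a divisor of degree prime to $\ell$ on $\tC$. Write $\tC^\circ=\tC\cap T^\circ$ and
$$N=\H_2(T^\circ,\tC^\circ),\qquad H'=\H_2(X',C;\Z/\ell),\qquad H=\H_2(X,C;\Z/\ell).$$
If $\cal E$ is the $\Z_\ell$-lattice spanned by the exceptional curves of $X'$, then $\Ker[H'\to H]={\cal E}/\ell$. The fibres of $f$ over $P$ are connected, so the curves $E_x\times{\rm pt}$ give an equivariant lifting $s\colon{\cal E}\to N$ with $\partial s=0$.

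\begin{lem}\label{N}
{\rm (a)} The map $N\to\H_2(X',C)$ is surjective, and its kernel is the image of $\H_2(T^\circ_C,\tC^\circ)$.

{\rm (b)} If $I$ is the inertia group at a point $a\in\A$ of codimension $1$, then $N^I\to H'^I\to H^I$ are surjective.

{\rm (c)} We have $\H^1(\A^{(1)},N^*)=0$ and $\H^2(\A^{(1)},H'^*)=0$.
\end{lem}
{\em Proof.} (a) Let $\cal C$ be the cone of $\Z/\ell^m\to Rf_*\Z/\ell^m$ for $f\colon T^\circ\to X'$. As $f$ is smooth, the costalk of $\cal C$ along a stratum of codimension $c$ is the corresponding cone over the stratum, shifted by $2c$. So it lies in degrees $\geq c+1$. By Artin vanishing on the affine surface $X'\setminus C$, we have $\H^i_c(X'\setminus C,{\cal C})=0$ for $i\leq2$. Since $C$ is generic, this gives $\H_2(T^\circ,T^\circ_C)\cong\H_2(X',C)$. Finally, $\H_1(\tC^\circ)\to\H_1(T_C^\circ)$ is surjective by Bertini's irreducibility theorem applied to \'etale covers.

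(b) The curve $C_a$ is integral with at most one node. Every element of $H'^I$ or $H^I$ is represented by a 2-chain on $X'$ with boundary in $U$, where $U$ is any given dense open subset of $C_a^{\rm sm}$. A 2-chain in general position lifts to $T^\circ$. Indeed, it meets the curves of $X'$ over which $f$ is not a fibre bundle in finitely many points, near which $f$ has sections, and the other fibres are connected.

It remains to move the boundary into $\tC_a^{\rm sm}$; the chain then extends to an invariant class on nearby fibres. So we need $\H_1(\tC_a^{\rm sm}\cap T_U^\circ)\to\H_1(T^\circ_U)$ to be surjective. If $C_a$ is not generic, then the sections of $\O(1)$ are generic over it and Bertini's theorem applies. Otherwise, either $\tC_a$ is equisingular with $\tC$, or it fails to be transversal to a stratum of $T'_C$ at some point. In the latter case it is generic among complete intersections with given 1-jets at that point, and Bertini's theorem applies again.

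(c) The group $\H_1(T^\circ)$ is generated by the homology of a general fibre of $f$. So the surjectivity just proved allows us to apply Lemma \ref{van}. $\Box$

\medskip

Let $\Lambda_0$ be the image of $N$ in $\H_1(\tC)$. It contains the lattice $\Lambda_1=\Ker[\H_1(\tC)\to\H_1(T'_C)]$ spanned by vanishing cycles. By strictness of weights, $\Lambda_0$ has finite index in $\Ker[\H_1(\tC)\to\H_1(T')]$. Hence it is the Tate module of an abelian variety $A_0$ over $K(\A)$ with a map to ${\rm Jac}(\tC)$.

The torsors $\Omega(C,f(t)-C\cdot E_{x_0},\Theta_t)$, for $t\in\tC$, form an $H$-torsor over $\tC$. Let $\rho\colon\H_1(\tC)\to H$ be its monodromy. Topologically, $\Theta$ is a chain homotopy modulo $\ell$ between $f$ and the constant map. Therefore $\rho\circ\partial$ is, up to sign, the natural map $N\to H$. Put $\Lambda=\Ker[\rho\colon\Lambda_0\to H]$. Lemma \ref{N} (a) and the lifting $s$ give
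$$\Lambda_0/\Lambda=H,\qquad\Lambda=\Lambda_1+\ell\Lambda_0,$$
and show that $\Lambda_0/\Lambda_1$ is a quotient of $\H_2(X',C)$.

Let $A\to A_0$ be the isogeny with kernel $H$ defined by $\Lambda$. Let $\Omega$ be the torsor of Lemma \ref{loc}, and let $W_\eta=A\times^H\Omega$. This $A$-torsor maps to $A_0$, and the fibre over zero is $\Omega$. We define $W$ to be a nice model of $W_\eta$ over $K$.

Let $p\in A_0(K(W))$ be the image of the generic point. For some $e$ prime to $\ell$, the point $ep$ is the class of a divisor $D$ on $\tC$. By geometric class field theory, the fibre of $A\to A_0$ over $ep$ is, up to sign, the torsor of the chain $\Theta_D$. So the torsor of $e\theta\pm\Theta_D$ is trivial. By (\ref{om}), $\xi$ vanishes over $K(W)$.

The Picard--Lefschetz formula, applied first to $\Lambda_1$ and then to the quotient $\Lambda/\Lambda_1$ of $\ell\H_2(X',C)$, shows that $\Lambda$ has no non-zero coinvariants under geometric monodromy. It also determines the invariant alternating forms $\omega\colon\Lambda\times\Lambda\to\QZ(1)$. Invariance under the transvection in $\delta$ gives $\omega(\delta,\cdot)=c\la\delta,\cdot\ra$, where $c$ is the same for conjugate $\delta$. Applying this twice, we get
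\begin{equation}\label{forms}
\omega(x,y)=c_1\la x,y\ra_{\tC}+c_2\la\ell^{-1}f_*x,\ell^{-1}f_*y\ra_C,\qquad c_1,c_2\in\QZ.
\end{equation}

\subsection{The Brauer group of $W$}

At each point of $\A$ of codimension 1 we have $\Omega^I\neq\emptyset$. Indeed, inertia acts trivially, or by $x\mapsto x\pm\la\partial x,\delta\ra\Delta$, and the affine function $\la\partial x,\delta\ra$ on $\Omega$ is surjective. By Lemma \ref{N} (b), $\Lambda_0^I\to H^I$ is surjective, so $H^I$ lies in the identity component of the N\'eron model of $A$. Thus $W_\eta$ extends to a torsor $\cal W$ under this identity component, over an open set $U\subset\A$ with complement of codimension $\geq2$. It maps to the corresponding model ${\cal A}_0$ of $A_0$. The fibres of ${\cal W}\to U$ are smooth and connected and $\Lambda$ has no coinvariants, so $W$ is $\ell$-connected.

Consider the Leray spectral sequence of ${\cal W}\to U$ with coefficients $\QZ(1)$. We have $R^1=j_*\Lambda^*$. The sheaf $R^2$ injects into the direct image of its generic stalk: an element of the kernel lies in $\H^1(I,\Lambda^*)$, which is dual to the Tate module $\Lambda^I$ of the special fibre, and so is detected by its residue.

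Let $b\in\Br(W)\{\ell\}$ and lift it to $\H^2({\cal W},\QZ(1))$. Multiples of the two forms in (\ref{forms}) are classes of line bundles on $W_\eta$. So we can choose the lifting to have zero image in $R^2$. It then defines $\bar b\in\H^1(\A^{(1)},\Lambda^*)$.

We claim that $\bar b$ lifts to $\H^1(\A^{(1)},\Lambda_0^*)$. Let $N_1=\Ker[N\to H]$ and $N'=\Ker[N\to H']$. By Lemma \ref{N} (b) and the existence of $s$, the duals of the inclusions $\Lambda\subset\Lambda_0$, $N'\subset N_1$, $N_1\subset N$ and $N'\subset N$ remain surjective after applying $j_*$. Let $b_1\in\H^1(\A^{(1)},N_1^*)$ be the pull-back of $\bar b$. Lemma \ref{N} (c) gives $\H^1(\A^{(1)},N'^*)=0$, so $b_1$ comes from a class
$$\chi\in\H^1(\A^{(1)},({\cal E}/\ell)^*)=\H^1(K,({\cal E}/\ell)^*).$$
As $\partial s=0$, this class dies in $\H^1(K,{\cal E}^*)$. But ${\cal E}^*$ is a permutation module over $\QZ$, so $\chi=0$ and $b_1=0$. The obstruction in $\H^2(\A^{(1)},H^*)$ to lifting $\bar b$ is the coboundary of $b_1$. This proves the claim.

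Since ${\cal A}_0\to U$ has a section, the lifting comes from a class $b_0\in\H^2({\cal A}_0,\QZ(1))$ that vanishes on the zero section. The difference of $b$ and the pull-back of $b_0$ comes from $U$, hence from $K$. So the restriction of $b$ to $\Omega$ comes from $\Br(K)$. By Lemma \ref{loc}, the total space of $\Omega$ has Zariski dense $K_v$-points for every $v$. These give the required adelic point, and Theorem \ref{W} is proved. $\Box$

\section{Selmer groups of twists}

From now on we assume the finiteness hypothesis of the main theorem.

\subsection{Cyclic covers}

Let $K'=K(\mu_\ell)$. Call $K$ {\em admissible} if $\ell=2$ or $[K':K]=2$; in the latter case let $\tau$ generate $\Gal(K'/K)$. A prime of $K$ is {\em inert} if it does not divide $\ell$ and stays prime in $K'$. In this section $K$ is admissible.

A nice curve $Y$ of genus $\geq5$ with Jacobian $J$ is {\em general} if the group $G=\Gal(K'(J[\ell])/K')$ is as follows. For odd $\ell$ it is ${\rm Sp}(J[\ell])$. For $\ell=2$, the curve has a rational theta characteristic and $G$ is the orthogonal group of the associated quadratic form. Then $J[\ell]$ is absolutely simple and $\H^1(G,J[\ell])=0$, see \cite{Po} for $\ell=2$.

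An inert prime $v$ is {\em special} for $Y$ if $Y$ has a regular model whose fibre at $v$ is geometrically integral, with exactly one node and with a smooth rational point. For odd $\ell$ we also require that the node is split, and that the Frobenius of $K'_v$ fixes no non-zero $\ell$-torsion point on the Jacobian of the normalisation.

\begin{lem}\label{gen}
Let $V$ be $\ell$-connected of dimension $\geq2$. Consider complete intersection curves of sufficiently ample divisors whose sum is congruent to the canonical class modulo $2$, passing through finitely many given rational points. Those in a suitable Hilbert set are general, with $K'(J[\ell])$ linearly disjoint over $K'$ from a given number field. Every sufficiently large inert prime $v$ is special for a non-empty $v$-adic open set of these curves.
\end{lem}
{\em Proof.} The geometric monodromy group modulo $\ell$ is the full symplectic or orthogonal group \cite{Jn,Be}. This gives the first claim. The same theorem applies to the normalisations of the curves with a node at a given point of a surface section, since they form a linear system on the blow-up. The second claim then follows from Chebotarev's theorem over finite fields. $\Box$

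\medskip

Let $F$ be either 1, or a section of the $4\ell$-th power of a line bundle on $Y$ with $d>0$ simple zeros. For $t\in K^\times$ let $p\colon Y_t\to Y$ be the cover $w^\ell=tF$. Let $P_t$ be the kernel of the norm ${\rm Pic}^0(Y_t)\to J$. Over $K'$ the ring $\O=\Z[\zeta]$, $\zeta\in\mu_\ell$ primitive, acts on $P_t$. Put $\pi=\zeta-\zeta^{-1}$ for odd $\ell$, and $\pi=2$ for $\ell=2$. The module $P[\pi]=P_t^{\mu_\ell}$ does not depend on $t$, and there is an exact sequence
$$0\lra J[\ell]\lra P[\pi]\lra R\lra0.$$
Here $R=0$ if $F=1$. Otherwise $R=(\F_\ell^d)_0/\F_\ell$ is the module of functions of sum zero on the branch points, modulo constants. The theta polarisation $\lambda\colon P_t\to P_t^\vee$ has kernel $J[\ell]$, and $\lambda'=\pi\lambda^{-1}$ has kernel $R$. Both isogenies are self-dual up to sign.

For large $d$ the $S_d$-module $R$ is absolutely simple. By Shapiro's lemma, $\H^1(S_d,R)$ is spanned by the class of the extension $\F_\ell^d/\F_\ell$.

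An inert prime of good reduction is {\em neutral} for $J[\ell]$ if the Frobenius of $K'_v$ has no non-zero fixed vector. It is neutral for $R$ if its Frobenius has cycle type $(1,d-1)$. In both cases the local cohomology of the module vanishes.

\subsection{Forcing a class to vanish}

We consider two situations. Each has two modules $N_1,N_2$ and two distinct primes $v_1,v_2$, and $v_2$ is neutral for $N_1$. Put $E=K'(N_1,N_2)$. We assume that $\Gal(E/K')=G_1\times G_2$, where $G_i$ is the group $G$ above or $S_d$.

\medskip

(I) $N_i=J_i[\ell]$ for general curves $Y_i$ with special primes $v_i$, and $F=1$ on both curves. We are given non-zero classes $c_i$ in the $\ell$-Selmer groups of $J_i$ over $K$, with $c_2$ trivial at $v_1$.

\smallskip

(II) $N_1=J[\ell]$ for a general curve $Y$ with special prime $v_1$, and $N_2=R$ with $d$ large. The group $\Gal(\ov E/E)$ acts non-trivially on $P[\pi]$. Modulo $v_1$ the branch points are distinct and smooth, with Frobenius of type $(1,d-1)$. Modulo $v_2$ exactly two of them collide, with discriminant of valuation one, and Frobenius permutes the others cyclically. We are given $c\in\H^1(K,P[\pi])$ which dies in every $\H^1(K_v,P_1)$, and whose image $c_2$ spans $\H^1(S_d,R)$. We put $c_1=0$.

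\begin{prop}\label{twist}
There is $t\in K^\times$ such that the given classes, namely $c_1,c_2$ in {\rm (I)} and $c$ in {\rm (II)}, die in the corresponding groups $\H^1(K,P_t)$. We can take $t$ to be a local $\ell$-th power at any finite set of places other than $v_1,v_2$, with $K(t^{1/\ell})$ a field linearly disjoint from $E$. In {\rm (II)}, at each prime where the valuation of $t$ is prime to $\ell$, some branch point has local degree prime to $\ell$.
\end{prop}
{\em Proof.} For a family $(t_v)$ of local elements, almost all units, let $\Sel_i\subset\H^1(K',N_i)$ be defined by the local Kummer images of the isogeny $\lambda$ or $\lambda'$ with kernel $N_i$, twisted by $t_v$. These local conditions are their own annihilators. We start with $t_v=1$ on a finite set $S$ containing the given places, the bad primes and the places over $\ell\infty$. We modify the family so that the given classes stay locally trivial in $P_{t_v}$, until $\Sel_i=\la c_i\ra$. We treat $i=1$ first. The modifications for $i=2$ will not affect $\Sel_1$.

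Poitou--Tate duality gives two rules, which may also be applied in a self-dual $\tau$-eigenspace.

\smallskip

(A) If the Selmer group surjects onto the local condition at $q$, and we replace this condition by a complement, then the new Selmer group is the kernel of this surjection.

(B) If the local cohomology is a plane with only two $\tau$-stable self-orthogonal lines, then passing from one to the other changes the dimension of the Selmer group by one.

\smallskip

Let $q$ be a good inert prime, neutral for one of the two modules. If $t_q$ is a unit, the local condition for the other module is the unramified one. If $t_q$ is a uniformiser, it is a complement to the unramified one. Indeed, the inertia invariants of $P_{t_q}[\ell^\infty]$ are then $P[\pi]$, so unramified classes inject into $\H^1(K'_q,P_{t_q})$; the same holds for $P^\vee_{t_q}$.

\smallskip

{\em Parity for odd $\ell$.} We show that taking $t_v$ to be a uniformiser at $v=v_i$ changes the parity of $\dim\Sel_i$.

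Let $N_i=J[\ell]$. Over $K'_v$ the Tate module of $P$ is the sum of a part without cohomology and a part of rank 2 over $\O\otimes\Z_\ell$. On the latter, a generator $u$ of inertia is unipotent and non-trivial modulo $\pi$. So $\H^1(K'_v,N_i)$ is a hyperbolic plane, and the untwisted condition is the unramified line. The node is split, so $\tau$ acts on this plane by $-1$ and the given class is trivial at $v$. After twisting, the inertia invariants of the corresponding part of $P[\ell^\infty]$ are $\Ker(\zeta u-1)\cong\O/\pi^2$. The Frobenius of $K_v$ acts on this module semilinearly. Its square is thus a $\tau$-invariant scalar congruent to 1 modulo $\pi$, hence equal to 1. Therefore the unramified line injects into $\H^1(K'_v,P_{t_v})$, and (B) applies.

Let $N_i=R$. Inertia acts by a reflection with eigenvalue $\equiv-1\bmod\pi$. So the Tate module is the sum of a part without cohomology and an unramified part, and twisting acts as at a good prime. On the inertia invariants of $R$, Frobenius has the eigenvalue $-1$ once and does not have the eigenvalue 1. Hence $c$ is trivial at $v$, and (B) applies.

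We may thus assume that $\dim(\Sel_i/\la c_i\ra)$ is even when $\ell$ is odd.

\smallskip

{\em Lowering the dimension.} We take $t_q$ to be a uniformiser at a new inert prime $q$, neutral for the other module. Let $g$ be its Frobenius on $N_i$.

For $\ell=2$, choose $b\in\Sel_i\setminus\la c_i\ra$. Take $g$ with one-dimensional coinvariants; for $R$ take the type $(1,1,d-2)$.

For odd $\ell$, choose two $\tau$-eigenclasses $b,b'\in\Sel_i$, independent modulo $c_i$. For $R$, take $g$ of type $(1,1,1,d-3)$, $(1,1,d-2)$ or $(2,d-2)$, according as their signs are $++$, $+-$ or $--$. For $J[\ell]$, take $g$ with simple eigenvalues $1$ and $-1$. If the two signs are equal in this case, we first use $b$ alone. By (A) and (B) this lowers one eigenspace by one and raises the other by one, after which opposite signs are available.

By the computation of $\H^1(G_i,N_i)$, the chosen classes stay independent over $E$. In (I) this remains true when $c_i$ is included. As $N_i$ is absolutely simple, their values on $\Gal(\ov E/E)$ can be prescribed arbitrarily. Chebotarev's theorem gives $q$ at which the chosen classes span the unramified cohomology, or its relevant eigenspace, and at which $c_i$ is trivial in (I).

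In (II) we also need $c$ to be trivial at $q$. For $i=2$ this holds because $g$ has a cycle of length prime to $\ell$. For $i=1$, the group $\Gal(\ov E/E)$ acts on the extension of $\F_\ell$ by $P[\pi]$ defined by $c$ through a submodule of
$$\Hom(\F_\ell^d/\F_\ell,N_1)=(\F_\ell^d)_0\otimes N_1 .$$
It acts non-trivially on $P[\pi]$, so this submodule is everything. It has no non-zero quotient on which $S_d$ acts trivially. So we can change $c({\rm Frob}_q)$ by any element of $N_1$ without changing the other values. As $q$ is neutral for $R$, this suffices.

Rule (A) now lowers the dimension, and we reach $\Sel_i=\la c_i\ra$.

\smallskip

{\em Globalisation.} Add the primes used so far to $S$, together with one prime neutral for both modules, at which we take a uniformiser. This last prime ensures linear disjointness. We seek $t\in K^\times$ with the classes $t_v$ modulo $\ell$-th powers at $S$, whose valuation is divisible by $\ell$ at all other primes, except at some that are neutral for both modules. By class field theory, $t$ exists if $\sum_{v\in S}\psi(t_v)=0$ for every character $\psi\colon\Gal(\ov K/K)\to\Z/\ell$ that is unramified outside $S$ and trivial at these neutral primes.

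Such a $\psi$ factors through $\Gal(E/K)$, so for odd $\ell$ it is zero. For $\ell=2$ it is a combination of the unique non-trivial characters $\psi_i$ of $G_i$. The character $\psi_i$ is ramified at $v_i$ and trivial at primes neutral for $N_i$. So, after treating $N_i$, we can correct its sum by a unit $t_{v_i}$. At $v_i$, inertia acts on the Tate module by a transvection that is non-trivial modulo 2. The component groups therefore have odd order, and the local conditions for $N_i$ and for the corresponding $P[2]$ stay unramified.

\smallskip

{\em Conclusion.} The $\pi$-Selmer group of $P_t$ over $K'$ is now spanned by the given class. Suppose that this class does not die over $K'$. Then $M=\Sha(P_t/K')\{\ell\}$ is a non-zero finite cyclic $\O$-module. Put $\varphi=\lambda'^{-1}$ in (I) and $\varphi=\lambda$ in (II). In both cases $\varphi$ is injective on $M$. So the Cassels--Tate pairing gives a non-degenerate form $B(x,y)=\la x,\varphi y\ra$ on $M$.

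For $\ell=2$, the polarisation $\varphi$ comes from a rational divisor. In (I) this is the twist of a symmetric theta divisor. In (II) it exists because $8\mid d$, so that $Y_t$ has a rational divisor class of degree $g(Y_t)-1$. Thus $B$ is alternating \cite{PS}, which is impossible on a cyclic group.

For odd $\ell$ we have $B(ax,y)=B(x,\bar ay)$ for $a\in\O$. The pairing attached to a polarisation is antisymmetric \cite{PS}, and $\bar\pi=\tau\pi=-\pi$. Hence
$$B(y,x)=-\varepsilon B(x,y),\qquad B(\tau x,\tau y)=\varepsilon B(x,y),$$
where $\varepsilon=-1$ in (I) and $\varepsilon=1$ in (II). For a generator $x$ with $\tau x=\pm x$ we get
$$B(x,ax)=\varepsilon B(x,\bar ax)=\varepsilon B(ax,x)=-B(x,ax).$$
So $B=0$, a contradiction. The class dies over $K'$, hence over $K$. $\Box$

\section{Curves with a locally trivial Brauer class}

Call $y\in\H^2(Y,\mu_\ell)$ a {\em Selmer class} if it is the class of a divisor over every $K_v$. Equivalently, its image $\alpha\in\Br(Y)$ is locally trivial. A field or a closed point {\em splits} $\alpha$ if $\alpha$ vanishes after the corresponding extension of constants.

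\subsection{Selmer classes of degree one}

\begin{prop}\label{selmer}
Let $K$ be admissible. Let $W$ be $\ell$-connected of dimension $\geq2$, with an adelic point orthogonal to $\Br(W)[\ell]$. Over an admissible extension of degree prime to $\ell$, the variety $W$ contains a general curve with a special prime and a Selmer class of degree one.
\end{prop}
{\em Proof.} For a nice curve $Y$ and $y\in\H^2(Y,\mu_\ell)$, let ${\mathfrak q}(y)\in\Br(K)$ be the trace of $\frac12y\cup y$ for odd $\ell$, and the trace of the Pontryagin square of $y$ for $\ell=2$. This is a quadratic function with polar form ${\rm tr}(y\cup y')$. It vanishes on divisor classes and on constants. Suppose that $y$ has degree one and is locally the sum of a divisor class and a constant $D_v$. Then ${\mathfrak q}(y)_v=D_v$, so $y-{\mathfrak q}(y)$ is a Selmer class. Thus we may work modulo local constants.

\smallskip

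{\em Auxiliary data.} Let $\A$ parametrise the complete intersections of Lemma \ref{gen}. For general $a\in\A$, consider the line joining $a$ to a fixed general point. There is an affine \'etale neighbourhood $U$ of $a$ in this line over which the direct image complex of $\mu_\ell$ from the family of curves is constant. So every $y\in\H^2(Y_a,\mu_\ell)$, over any extension field, extends to a class $\bf y$ on the family over $U$. Let $\partial=\ov U\setminus U$, where $\ov U$ is the smooth completion. Fix $m_0\in\partial$ over a nodal curve, with vanishing cycle $\delta$. Fix a geometric point $x$ of $Y_a$, and let $\bf x$ extend its class.

By Tsen's theorem, the Brauer class of $\bf x$ dies over a finite geometric cover $U_1\to U$. Put $n=\ell^2\deg(U_1/U)$. Let $U_2\to U_1$ be a finite cover over which $a'-a$, for $a'\in U$, becomes divisible by $n$ in the Picard group $\Pic(\ov U,\partial)$ of line bundles trivialised on $\partial$.

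Let $E$ be a finite Galois extension over which all these data are defined. We also require that the points of $\ov U_2$ above $\partial$, the two branches at the node, $J[\ell^2]$ and $\mu_{\ell^3}$ are rational over $E$. We make these choices for the generic point of $\A$ and then specialise. Thus $E$ is the specialisation of a fixed Galois extension ${\bf E}/K(\A)$.

\smallskip

{\em Choice of $a$.} The group $\H^2(W,\mu_\ell)$ is finite modulo constants, and representatives of its classes evaluate to zero at almost all places. Choose $a\in\A(K)$, with $Y=Y_a$, as follows. At the remaining places $Y$ passes close to the given adelic point, and at all others it has geometrically integral reduction. The curve $Y$ is general and has a special prime, and $\Gal(E/K)=\Gal({\bf E}/K(\A))$. Finally, for each class in $\H^1(\Gal({\bf E}/K(\A)),J[\ell])$ ramified along a divisor of $\A$, the point $a$ meets that divisor transversally modulo some large prime. The specialised class is then ramified at that prime, where the Kummer image is unramified.

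Let $\Sel$ be the $\ell$-Selmer group of $J$, and let $\Sel_0$ be the subgroup of classes dying over $E$. By our choice, $\Sel_0$ comes from $\H^1(\A^{(1)},J[\ell])$. By Lemma \ref{van} and the cohomology sequence of the pair $(W,Y)$, it comes from $\H^2(\ov W,\mu_\ell)^{\Gal}$, and hence from $\H^2(W,\mu_\ell)$. So $Y$ has local zero-cycles $z_v$ of degree one such that the character $\chi(b)=\sum_v{\rm inv}_v\,b(z_v)$ of $\Sel$ vanishes on $\Sel_0$.

\smallskip

{\em A class with one bad prime.} The map $\Gal(\ov E/E)\to\Hom(\Sel/\Sel_0,J[\ell])$ is surjective. So there is a large prime $q$, with $E\subset K_q$, such that $-\chi(b)$ is the local pairing of $b$ with $\varpi\cup\delta$ for all $b\in\Sel$. Here $\varpi$ is a uniformiser, and $\delta\in\H^1(Y_{K_q},\Z/\ell)$ is normalised to vanish at $x$.

We may assume that all classes in $\H^2(Y,\mu_\ell)$ that are locally divisor classes modulo constants have degree zero, for otherwise we are done. Then, modulo constants, they form the group $\Sel$. The Poitou--Tate sequence for $\H^2(Y,\mu_\ell)$, see \cite{Sa}, gives a class $y$ of degree one that is a divisor class at all $v\neq q$, and equals $z+\varpi\cup\delta$ at $q$ for some divisor $z$. Reciprocity for ${\mathfrak q}(y)$ gives $\delta(z)=0$.

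Thus $w=y_q-[x]\in\H^1(K_q,J[\ell])$ is the sum of $\varpi\cup\delta$ and an unramified class with values in $\delta^\perp$. Both lie in the Kummer image for any curve of the family that has split nodal reduction with vanishing cycle $\delta$. The first comes from the torus of the Raynaud uniformisation, and the second from the identity component of the N\'eron model.

\smallskip

{\em Moving the curve.} Let $m\equiv1\bmod n$ be large. For $h\in\H^0(\ov U,\O(ma-\partial))$ consider the effective divisor $a_h=\dv(1+h)+ma$ on $U$. We choose $h$ so that the Brauer class of $\bf y$ is locally constant at every place of $a_h$. This is an open condition at each place. Let $S\ni q$ be a finite set of places outside which all the data, including $\bf y$, have good reduction.

At $v\in S\setminus\{q\}$ take $h$ small, so that all points of $a_h$ are close to $a$. At the special prime we also make one of them simple and rational.

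At $q$, let $a_q\in U(K_q)$ be the image of a point of $U_2(K_q)$ and close to $m_0$. At $a_q$ the Brauer class of $\bf x$ is zero and that of $w$ is constant. Let $L/K_q$ be the abelian extension of exponent $\ell$ and degree $\ell^2$; it kills $w$. The class $ma-a_q\in\Pic(\ov U_{K_q},\partial)$ is divisible by $n$. By Riemann--Roch, it is the push-forward of an effective divisor on $(U_1)_L$, which we can choose so that the push-forward is reduced. At its points the Brauer class of $\bf y$ vanishes. This determines $h$ at $q$.

Let $v_0\notin S$ be a large prime that splits completely in $E$ and in a field over which $y=[x]$. Take $h$ close to $\varpi_0^{-r}h_0$, where $\varpi_0$ is a uniformiser, $r$ is large and divisible, and $h_0$ is integral with unit derivatives at the points of $\partial$. Then $a_h$ has one point near each point of $\partial$, and its other points are integral. For suitable values of the derivatives, the former points lift to $U_1(K_{v_0})$.

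At all other places take $h$ integral. Then $a_h$ is integral on $U$, and the Brauer class vanishes by good reduction.

Such an $h$ exists by strong approximation. By further congruence conditions \cite{Ek}, we can make $a_h$ a closed point whose residue field is linearly disjoint from $K'(J[\ell])$. Its degree is $m$. The fibre over $a_h$ is the required curve. $\Box$

\subsection{The index and the splitting fields}

\begin{prop}\label{index}
Let $Y$ be a general curve with a special prime over an admissible field. Let $y$ be a Selmer class of degree one. Then the index of its Brauer class $\alpha$ divides $\ell$.
\end{prop}
{\em Proof.} Choose $F$ of large degree as in (II). The conditions at $v_1$ and $v_2$ can be met by Chebotarev's theorem for curves over finite fields. The Galois conditions hold on a Hilbert set. Indeed, the liftings to $P[\pi]$ of the difference of two branch points $Q_1,Q_2$ correspond to the $\ell$-th roots of $Q_1-Q_2$ in $J$, and these form a connected cover of $Y\times Y$.

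We also arrange that at each place $y$ is the class of the norm of a divisor on $Y_1$. At the places of a large finite set other than $v_1,v_2$, we make $F$ an $\ell$-th power on the support of a divisor representing $y$. At the other primes we make the reduction of $F$ have a simple zero. The norm is then surjective modulo $\ell$, by class field theory over the residue field and Hensel's lemma.

Let $Q$ be a branch point and let $Q'$ be the point of $Y_t$ above it. Since $\deg y=1$, the class $\pm y$ is represented, modulo constants, by a cocycle $a_\sigma\in J$ with $\ell a_\sigma=\sigma Q-Q$. Put
$$c_\sigma=p^*a_\sigma-(\sigma Q'-Q')\ \in\ P[\pi].$$
This cocycle does not depend on $t$. Its image spans $\H^1(S_d,R)$, and its image in $\H^1(K,\Pic(\ov Y_t))$ is that of $\pm p^*\alpha$. Locally we have $a_\sigma=\sigma e-e$ with $Q-\ell e=\Nm(D)$ for a divisor $D$ on $Y_1$ over $K_v$. So $c$ is locally the coboundary of $p^*e-Q'+D\in P_1$.

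Proposition \ref{twist} gives $t$ such that $p^*\alpha\in\Br(Y_t)$ is constant. At every place $Y_t$ has a divisor of degree prime to $\ell$: it comes from $D$, from a branch point, or from a geometrically integral reduction. As $\alpha$ is locally trivial, $p^*\alpha=0$. $\Box$

\begin{prop}\label{norm}
Let $Y$ and $\alpha$ be as in Proposition $\ref{index}$. Let $V$ be $\ell$-connected and let $h_0,h_1\in V(K)$. There is a nice curve $B\to V$, with $K$-points $b_i$ over $h_i$, such that $b_1-b_0\in\Pic(B)/\ell$ is a linear combination of closed points that split $\alpha$.
\end{prop}
{\em Proof.} By Lemma \ref{gen} applied to $V\times\P^2$, we can choose $B$ so that $Y_1=Y$ and $Y_2=B$ are as in (I). The class $\alpha$ comes from some $a\in\Sha(J_1)\{\ell\}$. Any field that kills $a$ splits $\alpha$, because $Y$ has local divisors of degree prime to $\ell$. We show by induction on the order of $a$ that every $Q\in J_2(K)$ is, modulo $\ell J_2(K)$, a trace from a field that kills $a$.

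Write $Q=b-\deg(b)\,b_0$, where $b$ is a closed point of large degree whose residue field is linearly disjoint from $E$. We can assume that $b$ has two rational local points close to $b_0$ at each of $v_1$ and $v_2$. Then $Q$ is the trace of $b-b_0\in J_2(K(b))$. Replacing $K$ by $K(b)$, we may assume that $Q$ is locally divisible by $\ell$ at $v_1$, and that there is a second pair of primes like $v_1,v_2$.

If $Q\in\ell J_2(K)$ or $a=0$, we are done. Otherwise let $c_2$ be the Kummer class of $Q$, and let $c_1$ lift a multiple of $a$ of order $\ell$. Apply Proposition \ref{twist}, with $t$ trivial at the second pair of primes, and put $L=K(t^{1/\ell})$. For $J_i$ the variety $P_t$ is the kernel of the trace $R_{L/K}J_i\to J_i$. So $Q$ is a trace from $J_2(L)$, and the order of $a$ drops over $L$. The hypotheses persist over $L$, which completes the induction. $\Box$

\begin{cor}\label{pack}
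Let $W$ be $\ell$-connected over any number field $K$, with an adelic point orthogonal to $\Br(W)[\ell]$. After an extension of degree prime to $\ell$, there are a nice curve $Y\to W$ and a Selmer class of degree one on $Y$ for which the conclusions of Propositions $\ref{index}$ and $\ref{norm}$ hold.
\end{cor}
{\em Proof.} We may assume that $\dim W\geq2$ and that $K$ contains the admissible field $K_0=\Q(\mu_\ell)\cap\mathbb R$. The Weil restriction $W_0=R_{K/K_0}W$ is $\ell$-connected. The module $\H^2(\ov W_0,\mu_\ell)$ is induced from $\H^2(\ov W,\mu_\ell)$, so modulo constants every class in $\H^2(W_0,\mu_\ell)$ is a corestriction from $W$. Hence the three propositions apply to $W_0$, over an extension $K_1/K_0$ of degree prime to $\ell$. Pass to a factor $K_2$ of $K\otimes_{K_0}K_1$ of degree prime to $\ell$ over $K$. For a variety $V$ over $K_2$, apply Proposition \ref{norm} to $R_{K_2/K_1}V$. $\Box$

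\section{Main theorem}

\subsection{Unramified symbols}

\begin{prop}\label{symbol}
Let $Y$ and $\alpha$ be given by Corollary $\ref{pack}$. Let $Y'\to Y$ be a nice curve, and let $p\colon\Sigma\to Y'$ be a nice surface with a section, such that $\H^1(\ov\Sigma,\Z/\ell)=\H^1(\ov Y',\Z/\ell)$. If $u\in K(\Sigma)^\times$ and $\alpha\cup u\in\H^3(K(\Sigma),\mm)$ is unramified, then $\alpha\cup u=0$.
\end{prop}
{\em Proof.} Let $\cal D$ be the pull-back to $\Sigma$ of an Azumaya algebra of degree $\ell$ on $Y$ with class $\alpha$. On each component of $\dv(u)$, either $\alpha$ vanishes or the multiplicity is divisible by $\ell$. So there is a locally projective $\cal D$-lattice ${\cal M}\subset{\cal D}\otimes K(\Sigma)$ whose reduced norm is generated by $u^{-1}$.

For $n$ large, general maps ${\cal D}(-n)\to{\cal D}$ and ${\cal D}(-n)\to{\cal M}$ degenerate along smooth curves $D_0,D_1\in|\O(\ell n)|$. Their cokernels are $\alpha$-twisted line bundles ${\cal L}_0,{\cal L}_1$ on these curves. For suitable equations $s_0,s_1$ of the curves, $s_1/s_0$ is $u$ times a reduced norm. Thus $\alpha\cup u=\alpha\cup(s_1/s_0)$.

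For a twisted line bundle $\cal L$ on an integral curve $D\in|\O(\ell n)|$, put
$$\nu({\cal L})=\det p_*{\cal L}-\det p_*{\cal L}_0\ \in\ \Pic(Y').$$
The class $\nu({\cal L}_1)$ depends only on $\cal M$. Since $\alpha$ is locally trivial, it vanishes at all closed points, so we can make $D_1$ pass through any given closed points of the section. Twisting ${\cal L}_1$ by a divisor, we can therefore assume that $\nu({\cal L}_1)=0$.

Let $V_0$ be the moduli scheme of pairs $(D,{\cal L})$ with $\nu({\cal L})=0$. It is smooth and surjective over the locus of integral curves, whose complement has codimension $\geq2$. Its generic fibre is a torsor under the kernel of the norm ${\rm Jac}(D)\to{\rm Jac}(Y')$. This kernel is connected. As $\H_1(\Sigma)=\H_1(Y')$, its Tate module is spanned by vanishing cycles, and so has no coinvariants. Hence $\H^1(\ov V_0,\Z/\ell)=0$.

The projectivised spaces $\Hom({\cal D}(-m),{\cal L})$, for $m$ large, form a Severi--Brauer scheme over $V_0$, on which a universal twisted line bundle exists. Let $V$ be a smooth compactification of it. Then $V$ is $\ell$-connected, and the two pairs $(D_i,{\cal L}_i)$ lift to points $h_i\in V(K)$. Let $B\to V$ be given by Proposition \ref{norm}.

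For a closed point $b\in B$, let $s_b$ be an equation of the corresponding curve. Put
$$\phi(b)={\rm cores}_{K(b)/K}\big(\alpha\cup(s_b/s_0)\big)\ \in\ \H^3(K(\Sigma),\mm).$$
For a constant $c$ we have $\alpha\cup c=0$, by Kato's Hasse principle for $\H^3$ of function fields of curves \cite{Ka}. So $\phi(b)$ does not depend on the choice of $s_b$.

Let $s$ be an equation of the generic curve and let $g\in K(B)^\times$. Apply Weil reciprocity on $B_{K(\Sigma)}$ to $\alpha\cup(s/s_0)\cup g$. At the non-constant zeros of $s$ the residue vanishes, because $\alpha$ dies on the generic curve. The other residues add up to $\pm\phi(\dv(g))$. So $\phi$ factors through $\Pic(B)/\ell$. It vanishes on points that split $\alpha$. Hence $\alpha\cup u=\phi(b_1-b_0)=0$. $\Box$

\subsection{The Hasse principle}

\noindent{\bf Proof of part (1).} By the Merkurjev--Suslin theorem it is enough to treat a locally trivial class $\xi\in\H^3_\nr(X,\mm)$. We may freely pass to extensions $K/k$ of degree prime to $\ell$, so we assume that $x_0\in X(K)$. Theorem \ref{W} and Corollary \ref{pack} give a curve $Y$ and a Selmer class $y$ of degree one, with Brauer class $\alpha$. By specialisation from $W$, the class $\xi$ vanishes over $E=K(Y)$.

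Choose $\theta\in{\cal G}(X)$ with $\theta_\eta=\xi$. Its boundary lifts to a zero-cycle of degree zero, which is rationally equivalent to the difference of two $K$-points of a Hilbert scheme of points of $X$. This scheme is $\ell$-connected. By Proposition \ref{norm}, after adding a chain to $\theta$ we can assume that all points of $\partial\theta$ split $\alpha$. Adding the norm of a general chain from a field that splits $\alpha$, we can also assume that $\partial\theta\neq0$.

Over $E$ the class $\theta$ is a chain. Apply Corollary \ref{pres} and Lemma \ref{push}, with $x_0\in Z$. We get a smooth, geometrically integral $E$-variety $\Omega$ with an $E$-point. Take a curve in $\Omega$ through this point with the same geometric monodromy on $\H^1(\ov C,\Z/\ell)$, and a function on it of degree prime to $\ell$. Hilbert subsets of $\ov K(Y)$ contain elements of $E$ \cite[\S13.2]{FJ}. So some fibre of this function is the generic point of a nice curve $Y'\to Y$, of degree $e$ prime to $\ell$, with the following properties. Over $K(Y')$ we have
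$$\theta=[C,u],\qquad\dv(u)\equiv\partial\theta\bmod\ell,\qquad x_0\in C,$$
and $\H^1(\ov C,\Z/\ell)$ has no non-zero invariants over $\ov K(Y')$.

Let $\Sigma\to Y'$ be a nice model of $C$. It has a section, and $\H^1(\ov\Sigma,\Z/\ell)=\H^1(\ov Y',\Z/\ell)$. A component of $\dv(u)$ of multiplicity prime to $\ell$ lies over a closed point of $Y'$ or over a point of $\partial\theta$. In both cases $\alpha$ vanishes on it. So $\alpha\cup u$ is unramified, and it is zero by Proposition \ref{symbol}.

The equality $\theta=[C,u]$ spreads out over a dense open set $U\subset Y'$. The class $y$ vanishes at closed points, so its pull-back lifts to $\H^2_c(U,\mu_\ell)$. Take the cup-product with this lifting and push forward to the generic point of $X$. The projection formula gives
$$e\,\xi=\pm\,{\rm cores}_{K(\Sigma)/K(X)}(\alpha\cup u)=0,$$
where the corestriction is read as zero if $\Sigma$ does not dominate $X$. $\Box$

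\subsection{Zero-cycles}

Write $A_0$ for the Chow group of zero-cycles of degree zero.

\begin{lem}\label{padic}
Let $X$ be a nice surface over a local field $K$, with $x_0\in X(K)$ and $\H^0(X,\Omega^1)=0$. Then $A_0(X)$ is divisible modulo its torsion subgroup.
\end{lem}
{\em Proof.} Every zero-cycle lies on a smooth curve through $x_0$. By the structure of the groups of points of Jacobians, the only case to consider is $p$-divisibility over a $p$-adic field. It suffices to show that every homomorphism $\phi\colon A_0(X)\to\Z_p$ is zero. On a nice curve $C\subset X$ we have $\phi={\rm Tr}_{K/\Q_p}\int\omega_C$ for a unique $\omega_C\in\H^0(C,\Omega^1)$.

Near $x\in X(K)$ take coordinates $t_1,t_2$ given by two general pencils. The form on the curve $t_1=a$ is determined by the values of $\phi(\,\cdot-x_0)$ at finitely many points $(a,b_j)$. These points move on fixed curves, so the values are $\Q_p$-analytic in $a$. Hence $\phi(\,\cdot-x_0)$ is $\Q_p$-analytic near $x$. Expand it in the conjugates of $t_1,t_2$ over $\Q_p$, and let $\phi_x$ be the part that involves only $t_1,t_2$. Then $d\phi_x|_C=\omega_C$ for every nice curve $C$ through $x$.

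A regular form is determined by a jet of bounded order at $x_0$. So $\omega_C$ depends algebraically on $C$ in any sufficiently ample linear system with base point $x_0$. Its value at $x\in C(K)$ is the restriction of a covector that does not depend on $C$. Such pairs $(C,x)$ are Zariski dense, so the forms $\omega_C$ come from a rational 1-form on $X$. This form is regular on a general $C$, hence regular, hence zero. Thus $\omega_C=0$ for all smooth members, and $\phi=0$. $\Box$

\begin{theo}\label{E}
Let $X$ be as in the main theorem. Suppose that $V=\H^2(\ov X,\Q_\ell(1))$ is a semisimple Galois module, and that almost all reductions of $X$ satisfy the Tate conjecture. Suppose that for each simple summand $V'$ of $V$, Frobenius has the eigenvalue $1$ on $V'$ for a set of primes of positive density. Then the sequence
$$A_0(X)\{\ell\}\lra\prod_v\varprojlim_nA_0(X_{k_v})/\ell^n\lra\Hom(\Br(X)\{\ell\},\Q/\Z)$$
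is exact.
\end{theo}
{\em Proof.} By restriction and corestriction we can assume that $x_0\in X(k)$. Put $M=\H^2(\ov X,\QZ(2))$ and $T=M^*=\H^2(\ov X,\Z_\ell(1))$. For a field $K\supset k$ we identify $\H^1(K,M)$ with the group of classes in $\H^3(X_K,\QZ(2))$ that vanish at $x_0$. Let $N(K)$ be the subgroup of generically trivial classes. Part (1) says that a class in $\H^1(k,M)$ lies in $N(k)$ if it lies in every $N(k_v)$.

There is a natural surjection $N(K)\to A_0(X_K)\{\ell\}$, compatible up to sign with the Bockstein and cycle class maps, and $A_0(X_{k_v})[\ell]$ is finite \cite{CTSS}. By Lemma \ref{padic}, each factor of the middle group is finite and is a quotient of $N(k_v)$.

Let $S$ contain the places over $\ell\infty$ and those of bad reduction. For $v\notin S$ the factor is zero, by \cite[Cor.~0.10]{SS} and unramified class field theory \cite{KS}. Moreover, a class in $\H^3(k_v(X),\QZ(2))$ that is unramified on the smooth model vanishes \cite[Thm.~0.8]{SS}. So $N(k_v)$ contains the unramified classes of $\H^1(k_v,M)$. It also contains $\varpi\cup D\otimes\QZ$, where $\varpi$ is a uniformiser and $D\in T$ is the class of a divisor on the reduction.

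Let $(z_v)$ be orthogonal to $\Br(X)\{\ell\}$. For $v\in S$ lift $z_v$ to $\xi_v\in N(k_v)$. It is enough to find $\xi\in\H^1(k,M)$ that equals $\xi_v$ for $v\in S$ and lies in $N(k_v)$ for $v\notin S$.

For a finite set $S'$ of primes outside $S$, let $\Phi(S')$ be the group of classes in $\H^1(\O_S,T)$ orthogonal to $N(k_v)$ for all $v\in S'$. By Poitou--Tate duality, $\xi$ exists if $(\xi_v)$ is orthogonal to some $\Phi(S')$. A torsion class in $\H^1(\O_S,T)$ is the coboundary of an element of $\H^2(\ov X,\QZ(1))^{\Gal}$. This element comes from $\H^2(X,\QZ(1))$, and the pairing with $(\xi_v)$ is, up to sign, the Brauer--Manin pairing with $(z_v)$, which is zero. The module $\H^1(\O_S,T)$ is finitely generated. So it suffices to show that for each class $e$ of infinite order there are $v\notin S$ and $D$ as above with $\la e({\rm Frob}_v),D\ra\neq0$.

Let $e'\neq0$ be the projection of $e$ to a simple summand $V'$. The Zariski closure $G$ of the Galois image in ${\rm GL}(V')$ is reductive. So the closure of the image in $V'\rtimes G$, defined by $e'$, is the whole group. By hypothesis and Chebotarev's theorem, all elements of some connected component of $G$ have the eigenvalue 1. Hence $e'(g)\notin(g-1)V'$ on a non-empty Zariski open subset of $V'\rtimes G$, which contains infinitely many Frobenius elements. For these,
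$$e({\rm Frob}_v)\notin({\rm Frob}_v-1)V=(V^{{\rm Frob}_v})^\perp .$$
The Tate conjecture provides $D$. $\Box$

\medskip

\noindent{\bf Proof of part (2) and of the corollary.} Orthogonality to $\Br(k)$ forces the local degrees to agree. Subtracting a multiple of a zero-cycle of degree one, we are reduced to degree zero. So it is enough to check the hypotheses of Theorem \ref{E} for all $\ell$.

(i) Diagonal surfaces are dominated by products of curves, so their reductions satisfy the Tate conjecture \cite{Ta}. Over $\ov\Q_\ell$ the primitive cohomology is a sum of one-dimensional eigenspaces $V_\chi$ of $(\mu_d)^3$, where $V_\chi$ is dual to $V_{\chi^{-1}}$ and orthogonal to the others \cite[\S2]{GS}. The Galois group of $k(\mu_d)$ preserves these lines, so $V$ is semisimple.

Since $k$ has a real place, the elements $g$ that act on $\mu_d$ by inversion form a non-empty open coset. Such a $g$ is an isometry that exchanges $V_\chi$ and $V_{\chi^{-1}}$, so $g^2=1$ on $V$. If some $g$ has the eigenvalue 1 on $V'$, then so do all nearby elements. Otherwise the whole coset acts on $V'$ by $-1$, and an open subgroup acts trivially.

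(ii) Semisimplicity follows from the Kuga--Satake construction and Faltings' theorem. The Tate conjecture in odd characteristic is proved in \cite{MP}. The transcendental lattice has odd rank, so its field of Hodge endomorphisms is totally real and its rank over this field is odd. By the theorems of Zarhin and Tankeev, see \cite[\S2]{Ch}, the identity component of the $\ell$-adic monodromy group is, over $\ov\Q_\ell$, a product of odd special orthogonal groups acting through their standard representations. Each of its elements has the eigenvalue 1 on every summand.

(iii) Here $V$ is spanned by divisor classes, and the Galois group acts through a finite quotient. $\Box$

\end{document}
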